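# Almost-Optimal Distance Oracles for Dynamic Planar Digraphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given a planar digraph on $n$ vertices with non-negative arc weights, a dynamic distance oracle reports exact distances while the weights change. We give such an oracle with $n^{1+o(1)}$ preprocessing time and space, $n^{1/2+o(1)}$ amortized update time, and $\tilde O(\sqrt n)$ query time. Updates arrive online and may increase or decrease a weight arbitrarily. The best previous bound was $\tilde O(n^{2/3})$ per operation and goes back to Fakcharoenphol and Rao (2001). The exponent $1/2$ is optimal under the online matrix-vector (OMv) conjecture, as is our tradeoff for smaller update times. We also obtain exact vertex-labeled distance oracles for planar digraphs in which both weights and labels change.

## 1 Introduction

A *distance oracle* is a compact data structure that answers shortest path distance queries. For static planar graphs, the exact problem is settled up to subpolynomial factors. Long and Pettie [LP] achieve almost-linear space with polylogarithmic query time, and Mozes and Prigan [MP] obtain almost-linear construction time. For undirected planar graphs, Evald, Fredslund-Hansen and Wulff-Nilsen [EFW] transfer the space and query bounds to *vertex-labeled* queries, which ask for the distance to the nearest vertex with a given label.

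These oracles must be rebuilt when a weight changes, although in a road network travel times change constantly. In the *dynamic* problem the planar digraph is fixed, and an update assigns to one arc a new weight in $[0,\infty]$. In particular, arcs can be removed and restored. We determine the exponent of this problem, assuming the OMv conjecture for the lower bound.

### 1.1 Related work on dynamic distance oracles

Fakcharoenphol and Rao [FR] achieved $\tilde O(n^{2/3})$ time per operation, and later work [Kl, KMNS] improved logarithmic factors. Abboud and Dahlgaard [AD] showed that the product of the amortized update and query times cannot be $O(n^{1-\epsilon})$. Their theorem assumes the APSP conjecture, whose refutation has since been announced [AV], but they note that it also holds under OMv.

Das, Probst Gutenberg and Wulff-Nilsen [DPW] obtained $\tilde O(\sqrt n)$ when weights only decrease, or when all updates are known in advance. They ask whether the gap can be closed online, and whether the distances between the boundary vertices of a piece can be maintained in sublinear time. Karczmarz and Włodarczyk [KW] report that $2/3$ remains the best online exponent, even for undirected graphs. Faster oracles are known for approximate distances in undirected planar graphs [FGPP], and for approximate vertex-labeled queries when only labels change [LM].

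### 1.2 Our contributions

We use $\tilde O$ to hide factors $\log^{O(1)}n$ and $O^*$ to hide factors $2^{O(\log^{2/3}n\,\log\log n)}=n^{o(1)}$.

**Theorem 1.** *Let $G$ be an $n$-vertex planar digraph with arc weights in $[0,\infty]$, and let $1\le u\le\sqrt n$. There is a randomized data structure with $O^*(n)$ preprocessing time and space that processes any online sequence of $T$ weight changes in $O^*(n+Tu)$ time and answers exact distance queries in $\tilde O(n/u)$ time. The guarantees hold with high probability, also against an adaptive adversary.*

**Corollary 1.** *If each vertex has one of $\ell$ labels, then weight changes and label changes can be supported in $O^*(\ell\sqrt n)$ amortized time, and exact vertex-to-label queries in $\tilde O(\sqrt n)$ time, after $O^*(\ell n)$ preprocessing.*

After an update we recompute the boundary distances of the affected pieces, using the recursion on sources of Das et al. [DKPW]. Each intermediate result depends only on some region of the plane. We store it under a hash of the contents of that region and keep it after it stops being relevant, in the spirit of the historical paths of [DI]. The hashes come from a discrete Green's theorem, as used in [Cab].

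We then show that few distinct regions are ever needed. Only this proof looks at future updates: it uses the offline reduction of arbitrary updates to weight decreases [Epp, DPW]. The main difficulty is to compute each new result in subpolynomial amortized time, although shortest paths may cross a separator arbitrarily often.

Section 2 collects tools. Section 3 states the key lemma and derives our results from it. Section 4 describes the data structure behind the lemma, and Section 5 bounds its running time.

## 2 Preliminaries

Reals are added, subtracted and compared at unit cost. Put $L=\lceil\log^{1/3}n\rceil$ and $\lambda=2^L$. We rebuild everything after every $n$ updates, so only polynomially many events must hold with high probability. Correct answers reveal nothing about our random choices, so adaptivity does not help the adversary.

### 2.1 Planar graphs and networks

**Assumptions about the input.** By adding arcs of infinite weight and splitting vertices, we make $G$ connected and of maximum degree three, with each edge consisting of two opposite arcs. When discussing paths, we further expand each vertex into a small directed cycle, so that arcs only merge or split in pairs.

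A weight is a lexicographically ordered triple: an indicator of $\infty$, a real part, and a fixed random positive integer. By the isolation lemma [KS], every minimum below over paths, or over concatenations of two paths, is attained uniquely. Hence shortest paths with a common source, or a common target, form a tree. When comparing paths of a tree we draw them slightly apart, so that they are disjoint.

A *network* is a strongly connected plane digraph with dangling half-arcs, called *terminals*. Each terminal is an *entry* or an *exit*. The terminals end on the boundaries of $O(1)$ disjoint disks, called *holes*. The terminals of a hole are numbered along an arc of its boundary, its *segment*. The weight of a severed arc stays with its tail.

### 2.2 Signatures

Place a *marker* on each side of every arc, near its tail. Each marker has a random $O(\log n)$-bit *tag*, drawn afresh whenever the arc is updated. After $t$ updates, the *checkpoints* are the times $2^r\lfloor t/2^r\rfloor$ for $r\ge0$.

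The *signature* of a path is a vector of $O(\log n)$ coordinates, additive under concatenation:

1. its length;
2. its signed *crossing numbers* with fixed curves that join the holes and avoid the segments;
3. its *turning numbers*, meaning the total clockwise rotation in full turns, in certain fixed smooth drawings;
4. its *area coordinates*.

An area coordinate belongs to a weighting $\rho$ of the markers. Along a closed curve made of paths and parts of segments, it sums to $\sum_f\rho(f)\operatorname{wind}(f)$, where winding numbers are taken relative to a chosen hole. One weighting is given by the tags, and we call the resulting sum the *hash* of the curve. There is one more for each checkpoint, indicating the markers updated after it.

With high probability, two curves with equal hashes have the same winding number at every marker, and no marker with non-zero winding number was updated between the times at which the hashes were taken.

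A *signature oracle* for a network returns, in $\tilde O(1)$ time, the signature of the shortest path from a given entry to a given exit.

### 2.3 Monge matrices

A matrix is *Monge* if $M(y,x)+M(y',x')\le M(y,x')+M(y',x)$ whenever $y<y'$ and $x<x'$. Distances between two disjoint intervals on one hole form a Monge matrix, for a suitable orientation of the intervals.

More generally, let $R$ and $J$ be disjoint intervals on segments. Call them *parallel* if the four shortest paths from the extreme entries of $R$ to the extreme exits of $J$ have the same crossing numbers. Then no hole lies between these paths, and all shortest paths from $R$ to $J$ are homotopic. The usual crossing argument, applied in the universal cover, shows that their lengths form a Monge matrix.

Consecutive leaves of a tree bound disjoint regions, and each hole lies in at most one of them. So if one end of a shortest path is fixed and the other moves along a segment, the crossing numbers change $O(1)$ times.

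**Lemma 1** ([FR, KMNS]). *Suppose that the arcs of a digraph have non-negative weights and are given by Monge matrices with $q$ rows and columns in total. Then a shortest path tree can be computed with $\tilde O(q)$ time and matrix accesses.*

This applies to the distance matrix of a network with $k$ terminals, with $q=\tilde O(k)$. For each exit, partition the entries into $O(\log k)$ dyadic intervals parallel to it. The exits assigned to one interval form $O(1)$ Monge matrices with it.

### 2.4 Separators and decompositions

A *piece* is a connected set of vertices. It defines a network whose terminals come from the edges leaving it, with one hole in each face containing terminals.

**Lemma 2.** *In $\tilde O(n)$ time one can split $G$ recursively into two pieces at a time, down to single vertices, such that the depth is $O(\log n)$, every piece has $O(1)$ holes, and at each depth the squares of the numbers of terminals sum to $O(n)$.*

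*Proof.* A piece with $m$ vertices and bounded vertex weights can be split into two pieces by $O(\sqrt m)$ edges, leaving at most $3/4$ of the weight, plus $O(1)$, on each side. Either a bridge suffices, or we apply Miller's simple cycle separator theorem [Mil] to the dual of the central 2-connected block, whose faces have size at most three.

As in [KMS], balance vertices, terminals and holes in turn. A split creates at most one new hole on each side. If the piece has $k$ terminals and its children have $k_1$ and $k_2$, then $k_1^2+k_2^2\le1.1k^2+O(m)$. When terminals are balanced, the factor improves to $0.7$. The claims follow. ∎

## 3 The dynamic distance oracle

To *sew* a hole $\gamma$ of a network is to join its exits to its entries, using all of them, by disjoint curves inside $\gamma$. The following lemma is proved in Sections 4 and 5.

**Lemma 3.** *Let $P$ be obtained by sewing one hole of a network $H$ with at most $k$ terminals. Given an up-to-date signature oracle for $H$, one can maintain a signature oracle for $P$ under $T$ weight changes in $O^*(k^2+Tk)$ time and $O^*(k^2)$ space. Its queries do not call the oracle for $H$.*

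### 3.1 Preprocessing and update

Compute the decomposition of Lemma 2. Call a piece *large* if its children together have more than $u$ terminals, or if it has a large descendant. We maintain signature oracles for all other pieces.

Let $K$ be such a piece, with children $K_1,K_2$. Let $H_0$ consist of the children and one of the edges between them. We store the signatures from all entries to this edge and from it to all exits. Any other query to $H_0$ is a single query to a child.

The remaining edges between the children lie along a path in the dual. The holes of $K$ divide them into $O(1)$ groups of consecutive edges. Enclose each severed group in a thin disk, regarded as a hole of $H_0$. Then $K$ is obtained from $H_0$ by $O(1)$ sewings, and we apply Lemma 3 to each. An update is processed bottom-up in the $O(\log n)$ pieces that contain the arc.

**Maintaining signatures.** Crossing and turning numbers are sums of fixed arc labels. Each piece carries those needed by itself and its ancestors. Turning labels can be computed without a drawing, by solving along a dual spanning tree the equations stating that each face boundary turns once.

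For areas, give each piece a nearby base point. In a leaf, join the markers to it. Otherwise, join the base point of $K_r$ to that of $K$ by a curve $\kappa_r$ that stays close to $H_0$ and avoids the holes. Every marker now has a curve to the base point, and the area coordinate is the $\rho$-weighted sum of crossing numbers with these curves. For a path in a child, its value in $K$ is its value in the child plus $\sum_r\rho(K_r)\operatorname{cr}(\kappa_r)$. One further crossing number moves the reference point to any desired hole.

A stored checkpoint coordinate is read as zero once its checkpoint has advanced. This is correct because we use a stored value only while none of the markers it concerns has been updated.

**Time and space complexity.** By Lemmas 2 and 3, space and preprocessing time are $O^*(n)$, and $T$ updates take $O^*(n+Tu)$ time.

### 3.2 Query

To find the distance from $s$ to $t$, split all large pieces and all pieces containing $s$ or $t$. This partitions $G$ into pieces with signature oracles, with $s$ and $t$ as single vertices. Run Lemma 1 on the union of their distance matrices.

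**Correctness.** A shortest path decomposes into shortest entry-to-exit paths of these pieces.

**Time complexity.** There are $\tilde O(n/u^2)$ pieces in the partition. By Lemma 2 and Cauchy–Schwarz, they have $\tilde O(n/u)$ terminals. This proves Theorem 1.

For Corollary 1, maintain oracles for all pieces, each of which has $O(\sqrt n)$ terminals. For each piece and label, store the distance within the piece from each entry to that label. These values are obtained from those of the children by one application of Lemma 1 in the reversed graph. A query splits the pieces containing the query vertex, computes its distances to all their entries, and adds the stored values.

## 4 The sewing data structure

We discard the data structure after every $k$ updates. It therefore suffices to handle $k$ consecutive *versions* of the weights in $O^*(k^2)$ time. We treat each hole of $P$ separately and call its entries *sources*.

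Draw $P$ smoothly with the source hole unbounded. Make the source segment and the segment of the sewn hole $\gamma$ horizontal, with $H$ above both and all their terminals vertical. Number the terminals from left to right, and let $\theta$ denote the turning number in this drawing.

The terminals of $\gamma$ are *positions*. Its entries are *rows* and its exits are *columns*, and each row is sewn to a partner column. Let $P(i,v)$ be the shortest path in $P$ from source $i$ to $v$, with length $d(i,v)$ and turning number $\theta(i,v)$. Let $M$ denote distance in $H$.

For an exit $x$ of $H$, the last entry on $P(i,x)$ is the *parent* of $x$, and the subpath from there is its *chord*. The chord is *direct* if the parent is $i$. The paths from $i$ to the positions form a tree $T_i$. Its chords cut the surface outside the holes into *faces*.

### 4.1 Wedges

A *source interval* is an interval $I=[a,b]$ arising when the sources are split recursively at midpoints, with the two halves sharing the midpoint. A *step* is an interval $[i,i+1]$.

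The paths $P(a,x)$ and $P(b,x)$ merge at an *apex*. Together with the source segment they bound a closed disk, the *wedge* $W(I,x)$. It is the union of the wedges of the steps in $I$, which have disjoint interiors.

Call $x$ *regular* on $I$ if $x\notin W(I,x)$. A simple closed curve turns exactly once, so this is equivalent to $\theta(a,x)=\theta(b,x)$. Each $x$ is irregular on at most one step and the source intervals containing it.

If $x$ is regular, every $P(i,x)$ with $i\in I$ stays in the wedge until the apex, because it must meet a bounding path and then follow it. The *key* of $x$ consists of $I$ and the hash of the boundary of the wedge. For the midpoint $m$, the key determines:

* the difference between the signatures of $P(m,x)$ and $P(a,x)$;
* the last entry on $P(m,x)$ before the apex;
* the keys of $x$ for the two halves of $I$.

We store the first two items under the key in a dictionary $\mathcal D$, shared by all versions. For the current version we also store signatures and parents for the first and last source, computed by Lemma 1, and at the midpoints of all irregular pairs $(I,x)$.

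Any signature can then be recovered by descending through $O(\log k)$ source intervals. So can any parent: for regular $x$ it equals the parent at $a$ and $b$ if these agree, and is the stored entry otherwise. An update only has to supply the missing values.

### 4.2 Chords

A *block* is a dyadic interval of positions. Its neighborhood $N(R)$ consists of $R$ and up to $\lambda$ blocks of the same size on each side.

A non-direct chord of a column bounds a region together with the part of the segment between its ends. We say that this region is *under* the chord. The chord is *short* for $R$ if both ends lie in $N(R)$ and no hole is under it.

The *type* of a direct chord is its vector of crossing numbers. The type of any other chord records:

* its direction and the holes under it;
* at each depth, the block containing the parent, if this is within $4\lambda+4$ blocks of the column;
* for each checkpoint, whether a marker under the chord has been updated since.

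A column, and its partner row, is *quiet* on $I=[a,b]$ if it is regular and its chord has the same type at $a$ and $b$. The interval $I$ is *calm* for $R$ if all positions in $N(R)$ are quiet on it.

**Lemma 4.** *A column that is quiet on $I$ has constant type on $I$, and its parent moves only to the right. Each column is non-quiet on $\tilde O(\lambda)$ source intervals. If the chords of two quiet columns pass over a common point of the segment throughout $I$, their nesting order is constant.*

*Proof.* Order the rows and sources as leaves of the shortest path tree into the column $x$ in $H$. The rows appear in cyclic order, starting after $x$. On a regular interval the paths $P(i,x)$ arrive in left-to-right order, so the parent advances monotonically in this order. As it advances, the region under the chord first grows and then, after the direction changes, shrinks. Hence each type occupies an interval of the order. There are $\tilde O(\lambda)$ types.

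The nesting of equally directed chords is determined by their columns. If oppositely directed chords of $x,x'$ changed order between sources $a$ and $b$, then the chord of either column at $a$ would cross the chord of the other at $b$. Exchanging suffixes would give two opposite strict inequalities between $d(a,x)+d(b,x')$ and $d(a,x')+d(b,x)$. ∎

We group chords into *families*. Direct chords are grouped by type. Other chords are grouped by direction, by the set of holes under them and, if that set is empty, by the smallest block containing both ends.

The chords of a non-direct family are nested, so sorting them by column also sorts their parents. Only $O(\log k)$ families can reach or pass over a given position. We keep each family in a persistent search tree with range maxima of the checkpoint data. All local questions below, such as finding the outermost short chord over a point or the next chord around a row, then take $\tilde O(1)$ time by binary search.

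During the recursion on sources, a column enters its family when it becomes quiet. The families of a completed tree $T_m$ are obtained by adding the remaining columns. This costs $\tilde O(\lambda k)$ per version.

### 4.3 Windows

We begin with a fact about turning numbers.

**Lemma 5.** *Let $A$ and $B$ be disjoint simple paths from the source segment to rows $y$ and $z<y$, respectively. Suppose that a simple arc from $z$ to $y$ avoids both paths and is homotopic, outside the holes, to the interval $[z,y]$. If $B$ starts to the left of $A$, then $\theta(A)=\theta(B)$. Otherwise $\theta(A)=\theta(B)+1$.*

*Proof.* Follow $B$, the arc, $A$ backwards, and the source segment. The arc contributes half a clockwise turn. In the first case the segment contributes another half turn, and the simple closed curve is clockwise. In the second case the segment contributes minus half a turn, and the curve is counterclockwise. ∎

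Fix a source $i$ and a block $R$. We use the following notions.

* The *roof* consists of the outermost among the short chords with an end in $R$.
* The *span* $S$ is the union of $R$ and the intervals between the ends of the roof chords.
* For $v\in R$, let $s(v)$ be the first row of the roof chord passing over $v$ or ending at $v$. If there is none, let $s(v)=v$.
* The *window* is $V=s(R)$. Its first and last rows are $y_1$ and $y_2$.
* The left *guard* $g_1$ is the column of the outermost short chord over the gap just left of $R$. If there is none, it is the first position of $R$. The right guard $g_2$ is defined symmetrically.

The block is *good* for $i$ if every column in $R$ has a short chord, no short chord passes over all of $R$, and $\theta(i,y_1)=\theta(i,y_2)$. Write $\Theta(i)$ for this common value.

The path to $g_r$ passes through $y_r$, followed by at most one roof chord. By Lemma 4, the guards, goodness and $\Theta$ are therefore constant on a calm interval.

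Join consecutive rows of $V$ by arcs running just above the segment and the roof. We call these arcs *sides*. Each lies in one face of $T_i$.

**Lemma 6.** *Assume the first two conditions of goodness. Across a side, $\theta(i,\cdot)$ increases by $0$ or $1$, and each face has at most one side where it increases.*

*If $R$ is good, each side $e$ bounds a disk $\Omega_e$ below it, together with the paths to its ends. These disks form a disk $\Omega$ bounded by the sides, $P(i,y_1)$ and $P(i,y_2)$. The paths to all rows of $V$ pass through the branching point of these two paths and then stay in $\Omega$. None of them uses a non-short chord with an end in the interior of $S$.*

*Proof.* By Lemma 5, $\theta$ increases exactly when the left-to-right order of the two tree paths is reversed. Going around a face, the paths occur in cyclic order, so there is only one reversal.

If $R$ is good, there is no reversal, and the paths to $V$ are in the same order as their rows. A non-short chord with an end in the interior of $S$ starts at some $y\in V$. In the left-to-right order, its descendants lie after the paths to the earlier rows of $V$ and before the paths to the later ones. So it has no descendant in $V$. Hence the paths to $V$ never cross the curve formed by the sides, and the remaining claims follow. ∎

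For a good block and an exit $x\notin N(R)$, the *cost* of a row $y$ is $d(i,y)+M(y,x)$. The *winner* is the cheapest row in $V$. It is also the cheapest row in $S$: a path to $x$ from a row under a chord meets that chord, so the first row of the chord is cheaper.

Lemma 6 has the following consequence.

> **(F)** Suppose that $R$ is good for two sources with the same $y_1,y_2$, and that the four paths to these rows share a vertex $z$. Then the two sources have the same winner for every $x$.

Indeed, in both cases the winner minimizes $d(z,y)+M(y,x)$ over the rows in $[y_1,y_2]$.

The *outcome* of $(i,R,x)$ is *left* or *right*, according to the position of the winner relative to the middle of $R$. Although the window depends on the source, outcomes are monotone.

**Lemma 7.** *Order the sources for which $R$ is good lexicographically by $(\Theta(i),i)$. For fixed $x$, the outcome never changes from right to left in this order.*

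*Proof.* Let $i$ precede $i'$, with winners $y,z$ and spans $S,S'$. Suppose that $z$ is left and $y$ is right of the middle of $R$. By Lemma 5, the paths $P(i,y)$ and $P(i',z)$ cannot be disjoint and joined by an arc as described there.

We first show that $y\in S'$. Otherwise $y$ lies beyond $R$, so at source $i$ it starts a roof chord $c$ ending at a column of $R$. Let $c'$ be the roof chord at source $i'$ that passes over or ends at that column, and let $z'<y$ be its first row. The chord $c$ starts outside the closed region under $c'$ and ends inside it. Let $q$ be the last point at which it enters.

The paths $P(i,q)$ and $P(i',q)$ merge within $c$ and $c'$, so $P(i,y)$ and $P(i',z')$ are disjoint. The two chords, up to the merging point, form an arc from $z'$ to $y$ avoiding both paths. It is homotopic to $[z',y]$ because both chords are short. This contradicts Lemma 5. So $y\in S'$, and symmetrically $z\in S$.

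If $P(i,y)$ meets $P(i',z)$, exchanging suffixes shows that the cost of $z$ at $i$ plus the cost of $y$ at $i'$ is at most the sum of the winning costs. This contradicts uniqueness.

So the paths are disjoint. By Lemma 6, each of their chords with an end in $(z,y)$ is short. If all such chords had both ends there, an arc just above them would contradict Lemma 5. Hence, say, a chord of $P(i,y)$ passes over $z$. It starts at some row $y_0\in S$ with $y_0\ne y$, and it meets the shortest path in $H$ from $z$ to $x$.

Exchange the suffixes of the two winning walks at the meeting point. This gives a walk from $i$ whose last row is $y_0$ and a walk from $i'$ whose last row is $y$, with the same total length. This again contradicts uniqueness. ∎

In particular, for fixed $R$ and $x$, at most one calm source interval at each depth has different outcomes at its ends.

### 4.4 Searching a window

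Call an exit $x$ *far* from $R$ if it is parallel to $N(R)$. The shortest paths in $H$ from the extreme rows of $N(R)$ to $x$ then bound a disk without holes, the *fan* of $x$. A given $x$ is far from all but $O(\lambda)$ blocks at each depth.

A *probe* is a triple $(i,R,x)$ with $R$ good for $i$ and $x$ far from $R$. Its *fingerprint* consists of:

* $R$, $y_1$ and $y_2$;
* the hash of the curve formed by $P(i,y_1)$, the segment and $P(i,y_2)$;
* the hash of the boundary of the fan;
* the earliest checkpoint after which no marker under the roof was updated.

**Lemma 8.** *Probes with equal fingerprints have equal winners, even if their sources, exits and versions differ.*

*Proof.* The two fans agree, including their weights. So $M(\cdot,x)$ is the same on $N(R)$ for both probes, up to an additive constant. The paths to $y_1,y_2$ agree from their branching point $z$ onward. It suffices to show that, for either probe, the path from $z$ to its winner $y^*$ has no arc updated between the two versions. Each winner is then available to the other probe at no greater cost relative to $z$, and uniqueness finishes the proof.

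Let $U$ be the region between the sides and the segment. The first hashed curve has winding number $1_\Omega-1_U$. This accounts for all arcs of the path except those on chords in $U$.

One component of $\Omega\cap U$ touches the sides. Each other component is bounded only by the segment and the two bounding paths. It is therefore the same for both probes and lies under both roofs, so the checkpoint certifies that it is unchanged.

Finally, consider an outermost chord $c$ of the path in the component touching the sides. Say that $c$ lies left of $y^*$. Its upper side can be joined, within $\Omega$ and avoiding the path, to a side left of $y^*$. So its upper side is its left side, and $c$ runs from a row $y$ to a column between $y$ and $y^*$.

The chord $c$ does not meet the shortest path in $H$ from $y^*$ to $x$, since otherwise $y$ would be cheaper than $y^*$. It does not meet the shortest path from $y$ to $x$ again after leaving it. Hence $c$ stays between these two paths. So $c$ and all chords under it lie in the fan, and are unchanged. ∎

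We keep a second dictionary, also shared by all versions, that holds an outcome or a counter for each fingerprint seen.

Let $R$ be good for $i$, with map $s$. Call a block $R'\subseteq R$ *rough* if some roof chord of $R$ has one end in $R'$ and the other outside $N(R')$. If $R'$ is not rough and $|s(R')|>1$, then $R'$ is good, its window is $s(R')$, and its roof is part of the roof of $R$.

**Procedure** $\mathrm{Search}(i,R,x)$. Start at $R$ and treat each visited block $R'$ as follows. Return the cheapest candidate.

1. If $s(R')$ is a single row, make it a candidate.
2. Otherwise, if $R'$ is rough or $x$ is not far from $R'$, visit both halves.
3. Otherwise, try to deduce the outcome of $(i,R',x)$. On success, visit the indicated half. On failure, visit both halves.

The deduction in step 3 works as follows. Let $J\ni x$ be the largest dyadic interval of exits parallel to $N(R')$. By the Monge property, outcomes are monotone along $J$. Let $I=[a,b]$ be the largest source interval that is calm for $R'$ and has $a<i<b$. If there is none, do a binary search in $J$ at source $i$.

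Otherwise, binary searches at $a$ and $b$ find the interval $X\subseteq J$ of exits with outcome left at $a$ and right at $b$. If $x\notin X$, Lemma 7 gives its outcome. If $x\in X$, a binary search in $X$ at the midpoint yields the corresponding intervals for the two halves of $I$. We continue in the half containing $i$, and finish at the latest when $i$ is the midpoint.

Every comparison in these binary searches looks up a fingerprint. At the first missing outcome, the deduction fails and we increment the counter of that fingerprint. Once the counter has reached a threshold $B=O^*(1)$, we *evaluate* the probe, by a search from its block that visits both halves, and store the outcome.

**Correctness.** By Lemmas 7 and 8, the procedure returns the winner. A visit costs $\tilde O(1)$ time, excluding evaluations.

### 4.5 Handling an update

We process the source intervals top-down. At $I=[a,b]$ the trees $T_a,T_b$ are available, and we must complete $T_m$ for the midpoint $m$.

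**Colors.** A quiet column whose key is already in $\mathcal D$ is *white*. Any other regular column has its key as its color, and each irregular column has a color of its own. Rows take the colors of their partners. Signatures at $m$ are available for white positions. All positions of any other color share one unknown value $\delta$, the signature at $m$ minus the signature at $a$.

A quiet column is *moving* if its parents at $a$ and $b$ differ. If it is not moving, it keeps its chord throughout $I$ and has the same key as its parent.

The non-white moving quiet columns of one color and one family form a *comb*, and are its *teeth*. Their chords pass through a common apex and have a common parent. The teeth are consecutive among the quiet columns of the family, because a chord between two of them also passes through that apex.

The *representatives* are the non-quiet columns and the first and last tooth of each comb. Every non-white color has one. A white or non-moving quiet column remains so on subintervals. Hence the combs of a half of $I$ arise from the combs and non-quiet columns of $I$ by discarding and merging, in time near-linear in their number.

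**Rooms.** Draw the non-direct chords at $m$ of all quiet columns that are white or not moving. For this drawing, regard each entire family of quiet direct chords as one comb. For each comb, join consecutive teeth and also join the first tooth to the last. These curves do not cross. We call the resulting regions *rooms*.

Each representative, other than a quiet direct one, lies on the boundary of a room, the outer one in the case of a tooth. Call these rooms *relevant*. Since the chords of $T_m$ do not cross, one of the following holds for each representative $x$:

1. its parent is $m$;
2. its parent is a row on the boundary of its room;
3. it is a non-quiet column between two teeth of a comb, and its chord passes through their apex.

**Items.** Call a block *plain* if $N(R)$ contains no tooth and no non-quiet position, all drawn chords with an end in $R$ are short, and $\theta(m,y_1)=\theta(m,y_2)$. This can be tested, because turning numbers of quiet positions equal those at $a$. A plain block on the boundary of a relevant room is good for both $a$ and $m$, and its roof at $m$ has been drawn.

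Walk around each relevant room. At each position, take the largest plain block containing it and skip past that block. If there is none and the position is a row, take that row alone. We call the results *items*.

The items cover all rows on the boundaries of relevant rooms. The intervals $[y_1,y_2]$ of different items have disjoint interiors and contain no representative. So the cheapest costs from items to representatives satisfy the Monge inequality on any two disjoint intervals of $\gamma$. The usual recursive halving splits them into Monge matrices in which each item and representative occurs $O(\log k)$ times.

An item is *flat* if it is a non-white row, or a block whose guards have the same non-white color. By (F), its cheapest cost at $m$ is its cheapest cost at $a$ plus the $\delta$ of that color.

**Items that are not flat.** In each Monge matrix, use divide and conquer on the representatives. Find the cheapest item for the middle representative, by calling $\mathrm{Search}$ at source $m$, and split the items there.

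Such a search uses only chords of columns in $N(R)$, which are known, and signatures of rows in the window. If it needs the signature at $m$ of a non-white row, we *abort* it. We then declare $R$ not plain and repeat that part of the walk, replacing $R$ by smaller items. New flat items are set aside.

Removing rows does not invalidate earlier splits. So the process finds the parent of every representative whose parent lies in an item that is not flat at the end.

**The remaining paths.** Form a digraph on a root and the non-white colors. For each representative $x$, add the following arcs into its color:

* from the root, the cheaper of $M(m,x)$ and the best cost just found, minus $d(a,x)$;
* from the color of each flat item, its cheapest cost at source $a$, minus $d(a,x)$;
* from the color of each non-direct comb with $x$ between two teeth, the value $d(a,y)+M(y,x)-d(a,x)$, where $y$ is the parent of the comb at $a$.

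Arcs of the second kind are given implicitly by Monge matrices and evaluated by $\mathrm{Search}$ at source $a$. There are $O(\log k)$ arcs of the third kind per representative. Only arcs from the root can be negative, so Lemma 1 applies.

Each arc extends a real walk. By cases 1–3, induction along $T_m$ shows that the true shortest paths are represented. We thus obtain all values $\delta$ and all missing parents, and store them.

**Exits on other holes.** After completing all trees, repeat the recursion on source intervals for each hole $h$ of $P$. Keep only the irregular exits of $h$ and one exit for each key missing from $\mathcal D$. Draw the rooms of the complete tree $T_m$, in which only the direct families are combs. The parent of an exit of $h$ is $m$ or lies on the room containing $h$. Cover this room by items, omitting the condition on non-quiet positions, and search each item. This completes the update.

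## 5 Time complexity of the sewing data structure

### 5.1 Thin sets of blocks

A *tower* of height $0$ is a block. A tower of height $h+1$ is a block together with a tower of height $h$ inside each of its halves. The *rank* of a set of blocks is the largest height of a tower in it. A set is *thin* if its rank is $O(\log^{2/3}n)$.

**Lemma 9.**

1. *A union of sets of ranks $h_1,h_2,\dots$ has rank less than $\sum_r(h_r+1)$.*
2. *A set with $O(\lambda)$ blocks per depth has rank $O(L)$.*
3. *Given intervals with disjoint interiors, the blocks $R$ containing an end of an interval that is not contained in $N(R)$ form a thin set.*
4. *A descent that visits both halves only at the blocks of a thin set and at $c$ further blocks visits $O^*(1+c)$ blocks.*

*Proof.* Item 1 follows by induction on the height. Item 2 holds because a tower of height $h$ has at least $2^h$ blocks.

For item 3, let $R$ be the top of a tower. At most two intervals meet $R$ without being contained in it. One of the four subtowers two levels down avoids their ends. Its top $R'$ contains an end of an interval that lies in $R$ but not in $N(R')$, so $|R'|<|R|/\lambda$. Hence the rank is $O(\log n/L)$.

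For item 4, delete the $c$ further blocks from the descent. The size of a remaining tree of depth $D$ and rank $h$ satisfies $f(D,h)\le1+f(D-1,h)+f(D-1,h-1)$. It is therefore $(\log n)^{O(h+1)}$. ∎

### 5.2 Counting keys and searches

Arrange the $k$ versions as the leaves of a tree of depth $L$ and degree at most $\lceil k^{1/L}\rceil$. Call its nodes *epochs*. Each epoch has a reference weighting. An arc that is not updated between the versions of the epoch keeps its weight and tags. Every other arc is *suspended*, and gets a weight larger than all actual ones.

A version thus has reference weightings $G_0,\dots,G_L$, with $G_L$ the actual one. Let $F_j$ be the set of arcs suspended in $G_{j-1}$ but not in $G_j$, and call their markers *$j$-markers*. A shortest path of $G_j$ that avoids $F_j$ is also shortest in $G_{j-1}$. Each update contributes to the children of one epoch per depth, so

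$$\sum_{\text{non-root epochs}}(1+|F_j|)=O^*(k).\tag{1}$$

Call a row *stray* at $I$ if it is quiet and non-white, and is the parent at the midpoint of a white column.

**Lemma 10.** *Over all versions there are $O^*(k^2)$ distinct keys and $O^*(k^2)$ occurrences of stray rows.*

*Proof.* For a regular pair $(I,x)$, let its level be the largest $j$ such that the wedge contains a $j$-marker or the path from the apex to $x$ contains an arc $f\in F_j$. If there is none, the level is $0$. The wedge and the paths are the same in $G_j$.

Level $0$ accounts for $O(k^2)$ keys. For a fixed epoch of depth $j\ge1$, there are $\tilde O(k|F_j|)$ pairs $(I,x)$ with a $j$-marker in the wedge, because the wedges of one exit at one depth are interior-disjoint. In the other case, the key is determined by $(I,f)$. Now apply (1).

A stray row $y$ occurs with a given key in only one version, as that key is new. Let $x$ be a white child, and let $j$ be the larger of the levels of $x$ and $y$. If $j=0$, or $y$ has a $j$-marker in its wedge, count the pair $(I,y)$. Otherwise $x$ has level $j$, since the path to $y$ lies in the wedge of $x$. Then the key of $x$ determines $y$, and $G_j$ determines the key of $y$. The same bound follows. ∎

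A new key has $O(\log k)$ combs, because its teeth share a parent. By Lemmas 4 and 10, the total number of representatives is therefore $O^*(k^2)$.

**Lemma 11.** *The updates create $O^*(k^2)$ items and start $O^*(k^2)$ searches, not counting evaluations.*

*Proof.* Fix a version and a source interval with $p$ representatives and $r$ stray rows. We show that there are $O^*(1+p+r)$ items.

At each row of $T_m$, and at $m$, bundle consecutive outgoing chords whose columns have equal colors. Regard $m$ as white, and cut every bundle whose color differs from that of its parent. A cut bundle contains a non-quiet column, contains teeth, or is white and leaves a stray or non-quiet row. The non-moving children of a row are consecutive within each family. Hence there are $\tilde O(p+r)$ cuts.

The relevant rooms meet $O(1+p)$ faces of $T_m$ along their boundaries. Two of the connected parts left by the cuts cannot alternate twice around a face, so they form a Davenport–Schinzel sequence of order two, as in [EFW]. The incidence graph of parts and faces is planar. Hence the boundaries of these faces have $\tilde O(1+p+r)$ color changes. By Lemma 6, they have $O(1+p)$ sides across which $\theta$ increases.

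A block on which a search aborts has a color change in its span. A block failing only the turning condition contains such a side. Each change or side affects $\tilde O(\lambda)$ blocks.

Call a position *special* if it is non-quiet, an extreme tooth, a tooth nearest to a representative on either side within its comb, or an end of a chord that bounds a relevant room and has a hole or that room under it. There are $\tilde O(1+p)$ special positions, and each lies in $\tilde O(\lambda)$ neighborhoods. By planarity, at each depth the number of incidences between these blocks and the relevant rooms is linear in their number.

Any other non-plain block met by the walk around a room contains an end of a bounding chord that leaves its neighborhood. These chords have interior-disjoint intervals. Items 3 and 4 of Lemma 9 now give the claimed number of items.

The number of searches is near-linear in the number of items and representatives. For another hole, the same argument gives $O^*(1)$ items, each searched once per retained exit. Sum using Lemma 10. ∎

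### 5.3 The cost of searching

Let $R$ be a block. In any weighting, a *cell* of $R$ is a pair $(I,X)$ with the following properties:

* $I=[a,b]$ is calm for $R$, and $R$ is good on it;
* $X$ is a non-empty interval of exits, and the interval $X^+$ obtained by adding its two neighbors is parallel to $N(R)$;
* $X$ consists exactly of the exits in $X^+$ with outcome left at $a$ and right at $b$.

Here and below, types ignore checkpoints. A source interval has $O(1)$ cells. By Lemma 7, an exit lies in $X^+$ for $O(\log k)$ cells.

Most probes in a deduction belong to the binary search at the midpoint of a cell. The exceptions are the initial binary searches and those in which $X$ contains an end of $J$. A block has $O(\log k)$ possible intervals $J$. So, by Lemmas 4 and 7, there are $\tilde O(\lambda^2k)$ exceptional probes per version.

Call a side $e$ of a good block in $G_j$ *marked* if $\Omega_e$ contains a $j$-marker. Call it *crowded* if it is marked and its face has another marked side. For a fixed source, the disks $\Omega_e$ form a laminar family, in which sides of one face are siblings. So there are $O(|F_j|)$ crowded sides.

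All cells of $G_0$ are *light*. For $j\ge1$, a cell $(I,X)$ of $R$ in $G_j$ is light if one of the following holds:

* **(a)** $I$ is not calm for $R$ in $G_{j-1}$.
* **(b)** On some step of $I$, some position is non-quiet or has a $j$-marker in its wedge, and either it lies in $N(R)$ or it is a column with a parent in $N(R)$ at an end of the step.
* **(c)** For some source in $I$, a $j$-marker lies under a short chord, or a crowded side has an end in $N(R)$.
* **(d)** A $j$-marker lies in the fan of an exit of $X^+$, or between the paths in $H$ from the first row of $N(R)$ to two consecutive exits of $X^+$.

Each event in (a)–(c) affects $\tilde O(\lambda)$ blocks. For a fixed exit, a marker lies in $\tilde O(\lambda)$ fans. For a fixed block, it lies between $O(1)$ pairs of consecutive exits. Thus an epoch has $\tilde O(\lambda^2k(1+|F_j|))$ light cells. Since $G_0$ has $O(k^2)$ cells, (1) gives $O^*(k^2)$ light cells in total.

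Consider a cell that is not light. For a $j$-marker $f$ and $v\in N(R)$, let $\phi_f(v)$ be the clockwise winding number around $f$ of the curve formed by $P(i,g_1)$, the segment and the reverse of $P(i,v)$. By (b), it does not depend on $i\in I$. By (c), it agrees at the two ends of a short chord. For $v\in V$, it is $1$ if $f\in\Omega_e$ for a side $e$ left of $v$, and $0$ otherwise.

Call such a cell *heavy* if its window has a marked side, or if the paths to its window avoid $F_j$ but its guards in $G_{j-1}$ differ from those in $G_j$. Neither condition depends on $i\in I$.

**Lemma 12.** *A cell of $G_j$ that is neither light nor heavy is a cell of $G_{j-1}$, with the same roofs, windows, outcomes and hashes.*

*Proof.* By (d), all shortest paths in $H$ from $N(R)$ to $X^+$ use the same arcs of $F_j$. If they used one, all exits of $X^+$ would have the same winner. This is impossible, since at source $a$ the outcome changes within $X^+$. So these paths and their fans persist in $G_{j-1}$.

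No side is marked, so by (b) and (c) the paths from all sources in $I$ to the guards and window rows use the same arcs of $F_j$. Such an arc cannot lie on a roof chord. If there were one, (F) would give equal winners at $a$ and $b$, which is again impossible. So these paths, and the roof chords, persist.

Columns under the roof stay under it. Hence a new short chord could alter the roof only by passing over an end of $R$, which would change a guard. This does not happen, as the cell is not heavy. ∎

Starting with a cell of the actual version $G_L$, apply Lemma 12 until the cell is light or heavy in some $G_j$.

Let $\mathcal K$ contain the fingerprints of all exceptional probes and of all probes of cells that end up light. In the latter case, the probes and their hashes are determined by the light cell and its epoch. No marker under the roof is updated within the epoch. The checkpoint in the fingerprint is thus a fixed time rounded up to a multiple of a power of two, and has $O(\log n)$ possible values. Consequently,

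$$|\mathcal K|=O^*(k^2).\tag{2}$$

It remains to show that one search meets few heavy cells. For a chord leaving a row of the window, its left and right sides are taken in the direction of travel.

**Lemma 13.** *Let $(I,X)$ be a non-light cell of $R$ in $G_j$, with halves $R_0,R_1$, and let $i\in I$ and $x\in X$. A non-short chord starting between two marked sides of $s(R_0)$ has $x$ strictly on its right. One starting between two marked sides of $s(R_1)$ has $x$ strictly on its left.*

*Proof.* We prove the first claim; the second is symmetric, with the sources reversed. Suppose that the chord has $x$ on its left or ends at $x$. Let $f$ be a $j$-marker belonging to the later of the two sides. We show that the following statement persists up to the last source $b$ of $I$:

> Some non-short chord starts at a row $y\in R$ with $\phi_f(y)=0$, and has $x$ on its left or ends at $x$.

Slide the source continuously from $i$ to $i+1$, as in [CCE]. Positions switch from their old to their new paths, one apex at a time, and the paths in use always form a forest. The types in $N(R)$ do not change, so Lemma 6 applies to each of these forests.

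Consider the last non-short chord before the side of $f$. It also satisfies the displayed statement. Suppose that its column $x'$ switches from parent $y$ to parent $y'$. By (b), $x'$ is quiet on this step, so $y'\ge y$ is a row, and its wedge does not contain $f$.

The wedge lies immediately to the right of the old chord. If $y'$ were beyond the new span, the wedge would contain the side of $f$, which no chord separates from the old chord. It would then contain the disk below that side, and hence $f$. So $y'$ is in the span. Since it starts a non-short chord, it belongs to the new window.

The winding number of the wedge boundary around $f$ is $\phi_f(y')-\phi_f(y)$, plus one if $f$ lies between the two chords in $H$. This number is zero, so $\phi_f(y')=0$. The left side of the chord has only grown, and the statement persists.

Let $v$ be the last position of $R_0$. By Lemma 4, the column of the outermost short chord over the middle of $R$ is constant on $I$, or there is no such chord throughout. So $\phi_f(s(v))=1$ throughout $I$. At source $b$, the chord therefore starts in $R_0$ and separates all later window rows from $x$. The outcome at $b$ is left, contradicting $x\in X$. ∎

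**Lemma 14.** *In one search, the blocks at which the deduction fails in a cell that ends up heavy in $G_j$ have rank $O(L)$.*

*Proof.* Let the search have source $i$ and exit $x$, and take a tower of such blocks of height $h$. Each of their cells has $i\in I$ and $x\in X$. By Lemma 12, their roofs and windows in $G_j$ are the actual ones, and hence are parts of those of the top block. We work in $G_j$.

No side of the top block is crowded, so a non-short chord starts between any two of its marked sides. Suppose that a block of the tower has at least two marked sides in each half. By Lemma 13, it has a chord in its left half with $x$ on the right, and a chord in its right half with $x$ on the left. Since chords do not cross, two disjoint blocks cannot both have this property.

Hence one of the two subtowers has a top block with a half $R'$ whose window contains at most one marked side. There is a tower of height $h-2$ in $R'$. We claim that, for each of its blocks $R''$, the neighborhood $N(R'')$ contains an end of $R'$ or an end of that marked side.

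Suppose not. Then no side meeting $N(R'')$ is marked. So $R''$ is heavy for the second reason: the paths to its window avoid $F_j$, but its guards change in $G_{j-1}$.

Paths to the two ends of an unmarked side use the same arcs of $F_j$, and the roof of the top block avoids $F_j$ by (c). Therefore every chord of that roof that passes over or ends at a column of $N(R'')$ persists in $G_{j-1}$. All other columns of $N(R'')$ stay under these chords. So the guards do not change, a contradiction.

The subtower thus has $O(\lambda)$ blocks per depth, and Lemma 9 gives $h=O(L)$. ∎

**Proof of Lemma 3.** A search visits both halves at rough blocks, at blocks from which its exit is not far, at failures in heavy cells, and at failures with a fingerprint in $\mathcal K$. By Lemmas 9 and 14, the first three kinds together have rank $O(\log n/L+L^2)$, and so form a thin set. Hence there is a bound $Z=O^*(1)$ such that a search or evaluation with $c$ failures of the last kind visits at most $Z(1+c)$ blocks. Set $B=2Z$.

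Let $Q$ be the number of searches started by the updates, and let $Y$ be the total number of visits. Each visit increments at most one counter, so at most $Y/B$ evaluations are completed. Nested evaluations concern strictly smaller blocks, so $O(Q\log k)$ evaluations are aborted. A counter is incremented at most $B$ times, plus once per aborted evaluation. Therefore

$$Y\le Z\left(\frac YB+B|\mathcal K|+O(Q\log k)\right).$$

By (2) and Lemma 11, this gives $Y=O^*(k^2)$. All other work is near-linear in the number of items, representatives and non-quiet pairs. So $k$ versions take $O^*(k^2)$ time and space. This proves Lemma 3, and with it Theorem 1. ∎
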